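\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\bu}{\mathbf u}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\sa}{\mathsf a}
\newcommand{\sd}{\mathsf d}
\newcommand{\lW}{\langle W\rangle}
\newcommand{\R}{\mathbb R}
\newenvironment{pf}{\noindent\textbf{Proof}.}{\hfill$\Box$\medskip}

\begin{document}

\title{Sobolev stability and vanishing dissipation limit for supersonic no-slip boundary layers of the full compressible Navier-Stokes system}
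\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the full compressible Navier-Stokes system in a two-dimensional half space, with the no-slip condition and a prescribed wall temperature. In incompressible flow and in subsonic isentropic flow, Tollmien-Schlichting waves make shear boundary layers unstable in Sobolev spaces as the viscosity $\ve$ vanishes. We prove that this obstruction is absent for a supersonic stream along a hot wall. For a class of steady, forced viscous and thermal layers of order-one amplitude, and for every Prandtl number, the growth rate of the linearized equations is bounded uniformly in $\ve$ and in the wave number. Every perturbation which is polynomially small in $H^2$ stays small for a time of order $|\log\ve|$. This justifies the boundary layer expansion in $L^\infty$, and the vanishing dissipation limit with its sharp rate, without analytic or Gevrey regularity.

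\medskip
AMS: 35Q35, 76N20, 76E05
\end{abstract}

\section{Introduction and Main Results}

We consider a viscous, heat conducting, ideal polytropic gas which flows along a flat wall. In $\Omega=\mathbb T\times\R_+$, with coordinates $(x,y)$, its density, velocity and temperature $\cU^\ve=(\rho^\ve,\bu^\ve,\theta^\ve)$ satisfy
\begin{equation}\label{NS}
\begin{cases}
\rho^\ve_t+\dv(\rho^\ve\bu^\ve)=0,\\
\rho^\ve(\bu^\ve_t+\bu^\ve\cdot\nabla\bu^\ve)+\nabla p^\ve=\ve\mu\Delta\bu^\ve+\ve(\mu+\lambda)\nabla\dv\bu^\ve+F^\ve,\\
c_v\rho^\ve(\theta^\ve_t+\bu^\ve\cdot\nabla\theta^\ve)+p^\ve\dv\bu^\ve=\ve\kappa\Delta\theta^\ve+2\ve\mu|S\bu^\ve|^2+\ve\lambda(\dv\bu^\ve)^2+H^\ve .
\end{cases}
\end{equation}
Here $p^\ve=\rho^\ve\theta^\ve$, $S\bu$ is the symmetric part of $\nabla\bu$, and the sources $F^\ve,H^\ve$ are specified below. We write $c_v=1/(\gamma-1)$ and $c_p=\gamma c_v$. The constants satisfy
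\begin{equation}\label{coef}
\gamma>1,\qquad \mu>0,\qquad 2\mu+3\lambda\ge0,\qquad \kappa>0 .
\end{equation}
At the wall we impose
\begin{equation}\label{BC}
\bu^\ve=0,\qquad \theta^\ve=\Theta_w\qquad\mbox{on } y=0 .
\end{equation}
As $\ve\to0$, one expects convergence to a solution of the Euler equations, for which only the normal velocity vanishes at the wall. The mismatch is resolved in a layer of width $\sqrt\ve$.

When \eqref{BC} is replaced by Navier-slip conditions, the layer is weak and the solutions are uniformly Lipschitz. This was proved by Masmoudi-Rousset \cite{MR} for incompressible flow, by Paddick \cite{P} and Wang-Xin-Yong \cite{WXY} for isentropic flow, and by Y.~Wang \cite{W} for the full system in 3-D bounded domains. The limit then holds for data of finite regularity. Under \eqref{BC} the layer has amplitude of order one and gradient of order $\ve^{-1/2}$. The question is whether such a layer can also be stable under perturbations of finite regularity.

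For the {\it incompressible} equations the known answer is negative. The limit holds for analytic data \cite{SC}, and for data which are analytic near the wall \cite{Mae,KVW}. However, Grenier \cite{G} showed that layers which are unstable for the Euler equations invalidate Prandtl's expansion in Sobolev spaces. Grenier-Guo-Nguyen \cite{GGN} then showed that the other layers are destabilized by viscosity. They carry Tollmien-Schlichting waves, with wave number of order $\ve^{-3/8}$ and growth rate of order $\ve^{-1/4}$. The nonlinear consequences are studied in \cite{GN}. G\'erard-Varet, Maekawa and Masmoudi \cite{GMM,GMM2} proved that concave layers are stable in the Gevrey class $3/2$, which matches this growth. Sobolev stability can be restored by an additional field, as in magnetohydrodynamics \cite{LXY}.

For the {\it isentropic compressible} equations, Sueur \cite{Su} gave a conditional result of Kato type, and Wang-Wang-Zhang \cite{WWZ} justified the expansion for analytic data. Tollmien-Schlichting waves were constructed by Yang-Zhang \cite{YZ} for Mach numbers below $1/\sqrt3$, and by Masmoudi-Wang-Wu-Zhang \cite{MWWZ} in the whole subsonic range. At high Mach number there are unstable acoustic modes, the Mack modes \cite{Mack,MWWZ2}.

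For the {\it full compressible} equations, the boundary layer system is well posed in a Gevrey class \cite{WZ}. The formal theory suggests that temperature and supersonic speed matter for stability. Lees \cite{Lees} predicted that heat transfer can remove the two-dimensional viscous instability of a supersonic layer, and the supersonic triple-deck model has no such instability \cite{RT,Sm}. These arguments concern particular ranges of wave numbers and phase speeds. We know of no proof that a no-slip layer of the time-dependent Navier-Stokes equations, compressible or not, is stable in a Sobolev space at high Reynolds number. The purpose of this paper is to give one.

We work with shear layers, as in \cite{GGN,GMM,YZ,MWWZ}. We choose units in which the speed and the pressure of the free stream equal $1$. Let $U(Y),\Theta(Y)$ be smooth functions on $[0,\infty)$ with
\[
U(0)=0,\quad U(\infty)=1,\quad \Theta(0)=\Theta_w,\quad\Theta(\infty)=\Theta_\infty>0,
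\]
and put $\rho=1/\Theta$. Then
\begin{equation}\label{layer}
\cU^\ve_s=(\rho,U,0,\Theta)(y/\sqrt\ve)
\end{equation}
is a steady solution of \eqref{NS}, \eqref{BC} for the sources
\begin{equation}\label{force}
F^\ve=-(\mu U'',0)(y/\sqrt\ve),\qquad H^\ve=-(\kappa\Theta''+\mu U'^2)(y/\sqrt\ve).
\end{equation}
These sources are fixed throughout the paper. They are $O(\ve^{1/4})$ in $L^2$. The sound speed is $\sqrt{\gamma\Theta}$. We assume that, for some $C_0$ and all $Y\ge0$,
\begin{itemize}
\item[(H1)] $U'\ge C_0^{-1}e^{-Y}$, $\ \Theta'\le0$, and $|U^{(j)}|+|\Theta^{(j)}|\le C_0e^{-Y}$ for $1\le j\le4$;
\item[(H2)] $(\rho U')'\le -C_0^{-1}e^{-Y}$;
\item[(H3)] $\gamma\Theta_\infty<1$ and $(1-U)^2<\gamma\Theta$.
\end{itemize}
Condition (H2) is the compressible form of concavity. Condition (H3) says that the free stream is supersonic relative to the wall, while the gas in the layer is subsonic relative to the free stream. This is possible only if the wall is hot.

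Our main result is as follows.

\begin{theorem}[Uniform Stability]\label{thm1}
Assume \eqref{coef} and {\rm (H1)--(H3)}. There are constants $\ve_0>0$, $\Gamma>0$ and $N\ge1$ with the following property. Let $0<\ve\le\ve_0$ and $T>0$. Let the initial data $\cU_0^\ve$ satisfy \eqref{BC} and
\begin{equation}\label{data}
\|\cU^\ve_0-\cU^\ve_s\|_{H^2(\Omega)}\le\ve^{2N}e^{-\Gamma T}.
\end{equation}
Then \eqref{NS}, \eqref{BC}, \eqref{force} has a unique strong solution on $[0,T]$, and
\begin{equation}\label{main}
\|\cU^\ve(t)-\cU^\ve_s\|_{H^2(\Omega)}\le\ve^{-N}e^{\Gamma t}\|\cU^\ve_0-\cU^\ve_s\|_{H^2(\Omega)},\qquad 0\le t\le T.
\end{equation}
\end{theorem}

\begin{remark}\rm
The hypotheses hold for $U=1-e^{-Y}$ and $\Theta=\Theta_\infty+(\Theta_w-\Theta_\infty)e^{-Y}$ whenever
\[
\gamma\Theta_\infty<1<\gamma\Theta_w ,
\]
that is, whenever the stream is faster than its own sound speed and slower than the sound speed at the wall. Indeed $\rho U'=(\Theta_\infty e^Y+\Theta_w-\Theta_\infty)^{-1}$ and $\Theta\ge\Theta_we^{-Y}$. Thus every supersonic Mach number and every Prandtl number is covered. The same velocity profile is unstable in incompressible flow.
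\end{remark}

\begin{remark}\rm
The essential point in \eqref{main} is that $\Gamma$ does not depend on $\ve$. It comes from Theorem \ref{thm3} below, which excludes spectrum with real part larger than $\Gamma$ at all wave numbers.
\end{remark}

The outer flow of \eqref{layer} is the Euler solution $\cU^E=(1/\Theta_\infty,1,0,\Theta_\infty)$. Theorem \ref{thm1} gives the following limit.

\begin{theorem}[Vanishing Dissipation Limit]\label{thm2}
Under the assumptions of Theorem \ref{thm1}, let the data satisfy \eqref{BC} and $\|\cU^\ve_0-\cU^\ve_s\|_{H^2}\le\ve^{2N+1}$. Then, for $\ve$ small, $0\le t\le\Gamma^{-1}|\log\ve|$ and $2\le q<\infty$,
\[
\|\cU^\ve(t)-\cU_s^\ve\|_{L^\infty}\le C\ve^N,\qquad C_q^{-1}\ve^{\frac1{2q}}\le\|\cU^\ve(t)-\cU^E\|_{L^q}\le C_q\ve^{\frac1{2q}} .
\]
\end{theorem}

\begin{remark}\rm
We do not treat general Euler flows, or unforced layers which spread in time. The perturbations must be polynomially small, and our proof does not give explicit values of $N$ and $\Gamma$. The restriction to two dimensions appears to be essential, since the formal theory \cite{Sm} predicts unstable oblique waves in three dimensions.
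\end{remark}

We now describe the proof. The main task is a resolvent estimate, uniform in the wave number $\alpha$ (measured on the scale of the layer) and in the phase speed $c$. We argue by contradiction and compactness, as in the limiting absorption principle of \cite{WZZ} for the Rayleigh equation. We rescale a nearly null solution at a point where a weighted local norm is largest. We then show that the limit is nonzero, and that it solves a problem which has only the zero solution. Three facts are needed.

First, away from the critical layer $\{U=\re c\}$ there is an energy inequality for the good unknowns of Alinhac \cite{A}. It is a viscous version of Howard's identity \cite{H}. It disposes of $\re c\notin[0,1]$, and it selects outgoing sound waves at infinity.

Second, viscosity and heat conduction together produce the Lees-Lin jump \cite{LL} across the critical layer, at every Prandtl number. By (H2), its sign is incompatible with outgoing waves. Phase speeds with positive imaginary part are excluded by a functional of the kind used by Ripa \cite{Ri} for shallow water. This is where the second half of (H3) enters.

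Third, in the Tollmien-Schlichting range the critical layer merges with the wall layer. The wall layer relates the pressure to the displacement of the streamlines through a quotient $G$ of Airy functions. The outer flow gives a second relation. In a supersonic stream its coefficient is purely imaginary, and the two relations are compatible only if $G$ is negative. An inequality of Romanov \cite{Ro} shows that this never happens.

Section 2 contains the facts on Airy functions and operators that we need. The resolvent estimate is proved in Section 3. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 4 and 5.

\medskip
\noindent{\bf Notations:} $C$ and $c_0$ denote large and small positive constants which do not depend on the small parameters. We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. The $L^2$ norm is $\|\cdot\|$, and $\mu_0=2\mu+\lambda$.

\section{Preliminaries}

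Let $\sa(\zeta)=\mathrm{Ai}(e^{i\pi/6}\zeta)$, so that $\sa''=i\zeta\sa$. Put
\[
A(\zeta)=\int_0^\infty\sa(\zeta+t)\,dt,\qquad G(\zeta)=-A(\zeta)/\sa'(\zeta).
\]
We use the following result of Romanov \cite{Ro}; see also the appendix of \cite{CLWZ}:
\begin{equation}\label{Rom}
A(\zeta)\ne0\quad\mbox{and}\quad\re\frac{A'(\zeta)}{A(\zeta)}<0\qquad\mbox{for }\im\zeta\le0 .
\end{equation}

\begin{proposition}\label{p1}
Let $\im\zeta\le0$ and $\langle\zeta\rangle=1+|\zeta|$. Then
\begin{gather}
|\sa'(\zeta)/\sa(\zeta)|\sim\langle\zeta\rangle^{1/2},\qquad|\sa(\zeta+t)|\le|\sa(\zeta)|e^{-c_0\langle\zeta\rangle^{1/2}t}\quad(t\ge0),\label{a1}\\
|G(\zeta)|\sim\langle\zeta\rangle^{-1},\qquad|\arg G(\zeta)|\le\pi-c_0,\label{a2}\\
\int_0^\infty e^{-kt}\sa(\zeta+t)\,dt\ne0\qquad(k>0).\label{a3}
\end{gather}
\end{proposition}

\begin{pf}
Let $q=-\sa'/\sa$. Integration by parts gives
\[
\re(-\sa'\bar\sa)(\zeta)=\int_0^\infty\big(|\sa'|^2-\im\zeta\,|\sa|^2\big)(\zeta+t)\,dt>0,
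\]
so $\re q>0$. The asymptotics of $\mathrm{Ai}$ give $q/(i\zeta)^{1/2}\to1$ as $|\zeta|\to\infty$, and $|\arg(i\zeta)^{1/2}|\le\pi/4$. Hence $\re q\sim|q|\sim\langle\zeta\rangle^{1/2}$. Since $\int_0^t\langle\zeta+t'\rangle^{1/2}dt'\gtrsim t\langle\zeta\rangle^{1/2}$, we get \eqref{a1}.

Next, $G=q^{-1}(A/\sa)$. Both factors have positive real part, the second by \eqref{Rom} and $A'=-\sa$. So $G\notin(-\infty,0]$. By \eqref{a1} and dominated convergence, $qA/\sa\to1$ as $|\zeta|\to\infty$. Thus $i\zeta G\to1$, and \eqref{a2} follows by compactness.

Finally, the integral in \eqref{a3} equals $A(\zeta)-k\int_0^\infty e^{-kt}A(\zeta+t)dt$, and $|A(\zeta+t)|<|A(\zeta)|$ for $t>0$ by \eqref{Rom}.
\end{pf}

For a small parameter $h>0$ and a function $W$, we write
\[
\delta=h^{1/3},\qquad\lW=|W|+\delta .
\]

\begin{proposition}\label{p2}
On a fixed compact interval, let $g\sim1$ be real, and let $W\in C^1$ have constant imaginary part $-c_i\le0$. Assume $0\le W'\lesssim1$ and $|W|+W'\gtrsim1$. Let $\mathcal A=gW+ih\partial^2$. If $h$ is small, and $f\in H^2$ satisfies $f=0$ or $f'=0$ at each endpoint, then
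\begin{equation}\label{airy}
\|\lW f\|\lesssim\|\mathcal Af\|,\qquad\|f\|\lesssim\|\mathcal Af/\lW\| .
\end{equation}
\end{proposition}

\begin{pf}
Put $F=\|\mathcal Af\|$, $X=\delta\|f\|$ and $X_1=\delta^2\|f'\|$. The imaginary part of $\int\bar f\mathcal Af$ gives $c_i\|f\|\lesssim F$ and $X_1^2\lesssim FX$. The real part of $\int(\re W)\bar f\mathcal Af$ then gives $\|Wf\|^2\lesssim F^2+XX_1$.

The set $\{|W|\le\delta\}$ has measure $O(\delta)$, and $\|f\|_\infty^2\lesssim\|f\|\|f'\|+\|f\|^2$. Therefore $X\lesssim\|Wf\|+X_1$. These inequalities imply $X+\|Wf\|\lesssim F$, which is the first estimate. In particular $\mathcal A$, with the given boundary conditions, is invertible. It is symmetric for the pairing $\int f_1f_2$, so the second estimate follows by duality.
\end{pf}

\begin{proposition}\label{p3}
Let $B$ be a bounded real triangular $2\times2$ matrix with diagonal entries $\sim1$. Let $W_0(z)=W_0'(z-z_c)-ic_i$, with constants $W_0'\sim1$ and $c_i\ge0$. Define
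\[
\Psi(z)=i\int_0^\infty e^{-iW_0(z)\tau}\,e^{-hB(W_0')^2\tau^3/3}\,d\tau .
\]
Then $W_0\Psi+ihB\Psi''=\mathrm{Id}$, and
\begin{equation}\label{psi}
|\Psi-(W_0-i\delta)^{-1}\mathrm{Id}|\lesssim\delta\langle W_0\rangle^{-2},\qquad|\Psi'|\lesssim\langle W_0\rangle^{-2}.
\end{equation}
If $h,c_i\to0$ and $W_0',z_c$ converge, then $W_0'\Psi\to(z-z_c-i0)^{-1}\mathrm{Id}$ in distributions.
\end{proposition}

\begin{pf}
The integrand of $W_0\Psi+ihB\Psi''$ is $-\partial_\tau$ of the product of the two exponentials. This gives the equation. Next, $(W_0-i\delta)^{-1}=i\int_0^\infty e^{-iW_0\tau-\delta\tau}d\tau$. The functions $e^{-hB(W_0')^2\tau^3/3}-e^{-\delta\tau}$ and $\delta\tau e^{-hB(W_0')^2\tau^3/3}$ are smooth, rapidly decreasing functions of $\delta\tau$ which vanish at $0$. We obtain \eqref{psi} by a direct bound if $|W_0|\le\delta$, and by two integrations by parts otherwise. The last assertion is bounded convergence of the Fourier transforms.
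\end{pf}

\section{A priori Estimates}

Put $\nu=\sqrt\ve$. In this section we use $\nu^{-1}(t,x,y)$ as independent variables, and still call them $(t,x,y)$. Write
\begin{equation}\label{pert}
\rho^\ve=\rho(1+r),\qquad\bu^\ve=(U,0)+\bu,\qquad\theta^\ve=\Theta(1+\vt),
\end{equation}
with $\bu=(u,v)$ and $V=(r,\bu,\vt)$. We linearize and look for solutions proportional to $e^{st+i\alpha x}$. Set $\nabla=(i\alpha,\partial_y)$ and
\[
D=s+i\alpha U,\quad b=\Theta'/\Theta,\quad p=r+\vt,\quad\xi=\Theta\vt,\quad d=\dv\bu,\quad\cE=|\nabla\bu|+|\nabla\xi| .
\]
The resolvent problem on $\R_+$ is
\begin{equation}\label{res}
\begin{cases}
Dr-bv+d=f_0,\\
\rho\big(D\bu+(U'v,0)\big)+\nabla p=\nu\mu\Delta\bu+\nu(\mu+\lambda)\nabla d+(f_1,f_2),\\
c_v(D\vt+bv)+d=\nu\kappa\Delta\xi+2\nu\mu U'(u'+i\alpha v)+f_3,
\end{cases}
\end{equation}
with $r\in L^2$ and $(\bu,\vt)\in H^1_0$.

\begin{theorem}\label{thm3}
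There are $\nu_0,\Gamma,N_0>0$ such that, for $0<\nu\le\nu_0$, $\alpha\in\R$ and $\re s\ge\Gamma\nu$, every solution of \eqref{res} satisfies $\|V\|\le\nu^{-N_0}\|f\|$.
\end{theorem}

Suppose that this is false. Then there is a sequence of solutions, indexed by $n$, with
\begin{equation}\label{seq}
\nu\le1/n,\qquad\sigma:=\re s\ge n\nu,\qquad V\ne0,\qquad\|f\|\le\nu^n\|V\| .
\end{equation}
By conjugation we may assume $\alpha\ge0$. We omit the index $n$ and pass to subsequences freely. The following subsections lead to a contradiction.

\subsection{Energy Estimates}

Define the displacement $\eta=v/D$ and the good unknowns
\[
\tilde r=r-b\eta,\quad\tilde\bu=(u+U'\eta,v),\quad\tilde\vt=\vt+b\eta,\quad\tilde V=(\tilde r,\tilde\bu,\tilde\vt).
\]

\begin{lemma}\label{l1}
Let $0\le\chi\le1$ be a nondecreasing Lipschitz function on $\R_+$. Let $D_*$ be $D(0)$ or $D(\infty)$. Assume that on the support of $\chi$ one has $\alpha U'+|D_*|\lesssim|D|$, and that one of the following holds there:
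\[
{\rm(a)}\quad|D-D_*|\le|D|/4,\qquad\qquad{\rm(b)}\quad0\le\im D/\im D_*\le1 .
\]
Then, for $n$ large,
\begin{gather}
c_0\big(\sigma\|\chi\tilde V\|^2+\nu\|\chi\cE\|^2\big)\le\int(\chi^2)'\re(D_*\eta\bar p)\,dy+C\nu\|\chi'(\tilde V,U'\eta)\|^2+\frac C\nu\|f\|^2,\label{action}\\
\|\chi V\|\lesssim\|\chi\tilde V\|+\|\chi'U'\eta\|+\nu^{-1}\|f\| .\label{back}
\end{gather}
\end{lemma}

\begin{pf}
The left sides of \eqref{res} are
\[
D\tilde r+d,\qquad\rho D\tilde\bu+\nabla p,\qquad c_vD\tilde\vt+d .
\]
Moreover $p=\tilde r+\tilde\vt$ and $d=D\dv(\tilde\bu/D)$. The first equation thus reads
\[
\eta'=-\tilde r-i\alpha\tilde u/D+f_0/D .
\]
Since $|D|\ge\nu$, it follows that $U'|\nabla\eta|\lesssim|\tilde V|+\nu^{-1}|f|$ on the support of $\chi$. We have $U'\sim e^{-y}$, and $\|e^{-y}g\|\le\|e^{-y}g'\|$ when $g(0)=0$. Applying this to $g=\chi\eta$ gives \eqref{back}, and also
\[
\|\chi U'\eta\|+\|\chi\nabla(U'\eta)\|+\|\chi\nabla(b\eta)\|\lesssim\mathcal B:=\|\chi\tilde V\|+\|\chi'(\tilde V,U'\eta)\|+\nu^{-1}\|f\| .
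\]

Let $\mathfrak m=D_*/D$, so that $|\mathfrak m|+|\mathfrak m'|\lesssim1$. With $\tau=\im D$ and $\tau_*=\im D_*$,
\[
\re\mathfrak m=\frac{\sigma^2+\tau\tau_*}{|D|^2},\qquad\re(\mathfrak mD)=\sigma,\qquad\re(\bar{\mathfrak m}D)=\sigma\Big(1+\frac{2\tau(\tau_*-\tau)}{|D|^2}\Big).
\]
Under (a) or (b), the first number is at least $1/2$ and the last is at least $\sigma/2$.

Multiply the three equations by $\chi^2\mathfrak m\bar{\tilde r}$, $\chi^2\overline{\mathfrak m\tilde\bu}$ and $\chi^2\mathfrak m\bar{\tilde\vt}$. Integrate, add, and take the real part. The terms with $D$ give at least $c_0\sigma\|\chi\tilde V\|^2$. The terms with $d$ and $\nabla p$ give
\[
\re\int\chi^2\Big(\bar p\,\dv\frac{D_*\tilde\bu}D+\nabla p\cdot\overline{\Big(\frac{D_*\tilde\bu}D\Big)}\Big)dy=-\int(\chi^2)'\re(D_*\eta\bar p)\,dy .
\]
Because $\tilde\bu$ and $\tilde\vt$ vanish at the wall, the dissipative terms produce no boundary contribution. Together with the heating term they give at least $c_0\nu\|\chi\cE\|^2-C\nu\|\chi\cE\|\mathcal B$. The source gives at most $C\nu\mathcal B^2$. We absorb $C\nu\|\chi\tilde V\|^2$ using $\sigma\ge n\nu$, and obtain \eqref{action}.
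\end{pf}

For $\alpha>0$ put
\[
c=is/\alpha,\qquad c_i=\im c=\sigma/\alpha,\qquad W=U-c,\qquad h=\nu/\alpha .
\]
Then $D=i\alpha W$ and $h/c_i\le1/n$. We also introduce
\[
y_e=\max\{0,-\log|1-c|\}.
\]
Beyond this height, $W$ is close to its limit $1-c$.

\begin{lemma}\label{l2}
Along a subsequence, $\alpha>0$ and $c\to c_*$ with $0\le\re c_*\le1$. Moreover
\begin{equation}\label{range}
\sigma\lesssim1,\qquad\nu\le\alpha\lesssim\nu^{-1/2}.
\end{equation}
There is a constant $L$ such that Lemma \ref{l1} applies with $D_*=D(\infty)$ on $[y_e+L,\infty)$, and
\begin{equation}\label{loc}
\|V\|\le\nu^{-C}\|V\|_{L^2(0,y_e+L+1)},\qquad y_e\lesssim|\log\nu| .
\end{equation}
\end{lemma}

\begin{pf}
If $\alpha=0$ or $|c|\ge5$, Lemma \ref{l1}(a) applies with $\chi\equiv1$. If $c\to c_*$ with $\re c_*\notin[0,1]$, Lemma \ref{l1}(b) applies with $\chi\equiv1$. In both cases $\|V\|\lesssim\nu^{-1}\|f\|$, contrary to \eqref{seq}. So $c$ is bounded and $0\le\re c_*\le1$. It follows that $h\to0$, and hence $\alpha\ge\nu$.

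Testing \eqref{res} with $\bar V$ gives $\sigma\|V\|^2+\nu\|\cE\|^2\lesssim\|V\|^2$. Thus $\sigma\lesssim1$. For $\alpha>0$ define
\begin{equation}\label{bog}
\psi=(-i,1)\int_0^ye^{-\alpha(y-y')}p(y')\,dy'\in H_0^1,\qquad\dv\psi=p,\quad\|\nabla\psi\|\lesssim\|p\| .
\end{equation}
If $\alpha\ge1$, testing the momentum equation with $\bar\psi$ gives $\|p\|\lesssim\|\bu\|+\nu\|\cE\|+\|f\|$. Hence
\[
\|V\|\lesssim(\alpha^{-1}+\nu)\|\cE\|\lesssim(\alpha^{-1}+\nu)\nu^{-1/2}\|V\|,
\]
which proves \eqref{range}.

Finally, $U'\sim1-U\sim|1-c|e^{-(y-y_e)}$. So (a) holds on $[y_e+L,\infty)$ for $L$ large, and the first part of \eqref{loc} follows from Lemma \ref{l1} and \eqref{seq}. The second part follows from $|1-c|\ge c_i\gtrsim\nu^{3/2}$.
\end{pf}

\subsection{The Rescaled System}

Let $\phi=v/(i\alpha)$. Given a center $\bar y\ge0$ and scales $\ell,w>0$, put $y=\bar y+\ell z$ and
\[
\hat W=\frac Ww,\quad\hat p=\frac pw,\quad\hat\phi=\frac\phi\ell,\quad\hat b=\frac{\ell b}w,\quad\hat h=\frac h{\ell^2w},\quad a=\alpha\ell .
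\]
The functions $\rho,u,\xi$ are not multiplied by any factor. We drop the hats, and a prime now denotes $\partial_z$. Define
\[
\sd=u+\phi',\qquad\omega=u'+a^2\phi,\qquad P=p-iha^2\mu_0\sd .
\]
After elimination of $r$, the system \eqref{res} becomes
\begin{align}
&\sd=w\big[b\phi+W(\rho\xi-wp)\big],\label{e1}\\
&\rho(Wu+W'\phi)+P+ih\mu\omega'=0,\label{e2}\\
&P'=a^2(\rho W\phi-ih\mu\omega),\label{e3}\\
&c_p(\rho W\xi+b\phi)-wWp+ih\big[\kappa(\xi''-a^2\xi)+2\mu wW'(u'-a^2\phi)\big]=0.\label{e4}
\end{align}
Here $\rho'=-wb\rho$ and $|b|\lesssim W'$. Differentiating \eqref{e2}, and using \eqref{e1} and \eqref{e3}, gives
\begin{equation}\label{e5}
\rho W\omega+w\rho^2W'W\xi+ih\mu(\omega''-a^2\omega)=-\rho W''\phi-W(\rho'u-w^2\rho W'p).
\end{equation}
With $k=w^2/\gamma$, equations \eqref{e1} and \eqref{e4} also give
\begin{equation}\label{e6}
\sd=-kWp-\frac{ihw}{c_p}\big[\kappa(\xi''-a^2\xi)+2\mu wW'(u'-a^2\phi)\big].
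\end{equation}

We have left out the terms coming from $f$, for the following reason. In each normalization used below they are $O(\nu^{n-C})$ in $L^2$. On a bounded interval, the one in \eqref{e2} is removed by adding a multiple of its primitive to $\omega$. After this, none of them is differentiated. All the parameters by which we divide are bounded below by fixed powers of $\nu$. So these terms do not affect any estimate, and we continue to omit them.

Where $|W|\sim1$, the system is a perturbation of two first order equations. Take $\ell=1$, $w\lesssim1$, and suppose that $|W|\sim1$ and $W'\lesssim1$. Put
\[
\eta=\frac\phi W,\qquad m=\rho W^2,\qquad\tilde\eta=\eta-ih\Big(\frac{\mu\omega}m-\frac{w\kappa\xi'}{c_pW}\Big),\qquad Z=(P,a\tilde\eta).
\]
We have $W\eta'=\sd-(u+W'\eta)$. Substituting \eqref{e2} and \eqref{e6}, and using \eqref{e3}, we find
\begin{equation}\label{slow}
Z'=a\begin{pmatrix}0&m\\m^{-1}-k&0\end{pmatrix}Z+\mathsf e,\qquad|\mathsf e|\lesssim a(1+a)h\cE,\qquad|Z-(p,a\eta)|\lesssim ah\cE .
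\end{equation}

\subsection{Compactness across the Critical Layer}

We may assume that either $\alpha\to\infty$ or $\alpha$ converges. Put $\ell=1/\alpha$ in the first case and $\ell=1$ in the second. In the variables of \eqref{res}, define
\begin{gather*}
w(y)=|W(y)|+\ell U'(y)+h\ell^{-2},\\
\cN(y)^2=\frac1\ell\int_y^{y+\ell}\Big(\frac{|\phi|^2}{\ell^2}+|u|^2+\frac{|p|^2}{w(y)^2}+\frac{h|\xi|^2}{\ell^2w(y)}\Big)dy' .
\end{gather*}
The function $w$ is bounded, and it changes by a bounded factor over a distance $O(\ell)$. The function $\cN$ is continuous and tends to $0$ at infinity.

In the next two subsections we choose a weight $0<\varpi\le1$ with $|\varpi'|\lesssim\varpi/\ell$. We take a maximum point $y^*$ of $\varpi\cN$, and normalize $\cN(y^*)=1$. The weight will be such that $\|V\|\le\nu^{-C}$, so that $f$ is indeed negligible.

We then rescale with $w=w(\bar y)$. We take $\bar y=y^*$ if $y^*/\ell\to\infty$, and $\bar y=0$ if $y^*/\ell$ is bounded. The limiting interval is $I=\R$ or $I=[0,\infty)$, respectively. In the new variables $(\phi,u,p,\sqrt h\xi)$ is bounded in $L^2_{loc}(I)$, and its norm on a fixed compact interval is bounded below. Also
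\[
|W(0)|+W'(0)+h=1 .
\]
We may assume that $a,w,h$ converge, that $W,\rho$ converge in $C^2_{loc}$, and that $b$ converges in $C^1_{loc}$. The limit of $W'$ is either identically zero or everywhere positive. Let $h_*=\lim h$. By \eqref{range} and $h/c_i\to0$, the case $h_*>0$ occurs only if $\alpha\to\infty$ and $w\to0$.

If $I=[0,\infty)$ and $W'(0)\sim1$, define
\begin{equation}\label{K}
\delta_1=\Big(\frac{h\mu}{\rho(0)W'(0)}\Big)^{1/3},\qquad\zeta=\frac{W(0)}{W'(0)\delta_1},\qquad K=-i\frac{\delta_1^2}{h\mu}\,G(\zeta).
\end{equation}
Note that $\im\zeta\le0$.

\begin{lemma}\label{l3}
Along a subsequence, $(\phi,u,p,\sqrt h\xi)$ converges strongly in $L^2_{loc}(I)$. In particular the limit is not zero.

If $h_*=0$, then $\lW\xi$ is bounded in $L^2_{loc}$, $\sqrt h\xi\to0$, and $\phi,P$ are bounded in $H^1_{loc}$. The limit, denoted by the same letters, satisfies
\begin{equation}\label{ray}
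\rho(Wu+W'\phi)+p=0,\qquad p'=a^2\rho W\phi,\qquad\phi'=-u-kWp,
\end{equation}
and $\phi(0)=0$ if $I=[0,\infty)$. Moreover:

{\rm(i)} If the limit $W$ vanishes at an interior point $z_*$, then
\[
u+\frac{(\rho W')'\phi}{\rho W'}(z_*)\,\log(z-z_*-i0)\in H^1\quad\mbox{near }z_* .
\]

{\rm(ii)} If $I=[0,\infty)$ and the limit $W$ vanishes at $0$, then the limit $u$ is in $H^1$ near $0$. Its value at $0$ is the limit of $KP(0)$.
\end{lemma}

\begin{pf}
In this proof $O(1)$ means bounded in $L^2$ on compact subintervals of $I$.

{\it Step 1: first bounds.} By \eqref{e1}, $\sqrt h\,\sd=O(1)$. Hence $\sqrt h\phi'=O(1)$ and $P-p=O(\sqrt h)$. By \eqref{e2}, $h\omega'$ and $hu''$ are $O(1)$. By interpolation, so are $\sqrt hu'$ and $\sqrt h\omega$. Then \eqref{e3} bounds $P$ in $H^1_{loc}$. Equation \eqref{e4} gives $h^{3/2}\xi''=O(1)$, and hence $h\xi'=O(1)$.

If $h_*>0$, these bounds give compactness of $\phi,u,P,\xi$. Since $w\to0$, we have $\sd\to0$, so $p$ is compact as well.

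From now on $h\to0$, so that $|W|+W'\gtrsim1$ locally. We apply Proposition \ref{p2} after multiplication by a cutoff, whose derivative is supported away from the wall and from the zero of the limit $W$. For $\xi$ and $\omega$ the commutators are $O(1)$, and they are supported where $\lW\sim1$.

By \eqref{e4} and \eqref{airy}, $\lW\xi=O(1)$. Thus $\sqrt h\xi\to0$, and $\sd=O(1)$ by \eqref{e1}. So $\phi$ is bounded in $H^1_{loc}$, and $\phi,p$ are compact. Passing to the limit in \eqref{e2}, \eqref{e3} and \eqref{e6} gives \eqref{ray}.

Next, \eqref{e2} says that $\rho Wu+ih\mu u''$ converges strongly in $L^2_{loc}$, and $hu'\to0$. On an interval where the limit $W$ does not vanish, apply \eqref{airy} to the difference between the localized $u$ and a smooth, compactly supported approximation of its weak limit. This shows that $u$ converges strongly there, including at the wall. It remains to study a zero of the limit $W$. Near it, $W'\sim1$ and $\im W\to0$.

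{\it Step 2: the singular part.} Let $z_c$ be the zero of $\re W$. If there is none, we are in case (ii), and we put $z_c=0$. In both cases $|W|\gtrsim|z-z_c|$. Hardy's inequality therefore gives $\phi=\phi(z_c)+\lW O(1)$. Since $\sqrt h\le\delta$, equations \eqref{e4} and \eqref{e5} for $X=(\omega,\xi)^t$ take the form
\begin{equation}\label{X}
W\mathsf AX+ih\mathsf BX''=\phi(z_c)\,\mathsf b(z_c)+\lW O(1),
\end{equation}
where
\[
\mathsf A=\begin{pmatrix}\rho&w\rho^2W'\\0&c_p\rho\end{pmatrix},\qquad\mathsf B=\begin{pmatrix}\mu&0\\0&\kappa\end{pmatrix},\qquad\mathsf b=-\begin{pmatrix}\rho W''\\c_pb\end{pmatrix}.
\]
Take $\Psi$ from Proposition \ref{p3}, with $B=\mathsf A(z_c)^{-1}\mathsf B$ and with $W_0$ the tangent line of $W$ at $z_c$. Put
\[
X^s=(\omega^s,\xi^s)^t=\phi(z_c)\,\Psi\,(\mathsf A^{-1}\mathsf b)(z_c).
\]
If $z_c=0$ is the wall, then $\phi(z_c)=0$ and we simply put $X^s=0$. By \eqref{psi},
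\[
|(W\mathsf A-W_0\mathsf A(z_c))X^s|\lesssim|z-z_c| .
\]
Hence $X-X^s$ satisfies \eqref{X} with right side $\lW O(1)$. Using $\rho'=-wb\rho$, one finds that the first component of $\mathsf A^{-1}\mathsf b$ is $-(\rho W')'/\rho$.

{\it Step 3: an interior zero.} Apply the second estimate in \eqref{airy}, first to $\xi-\xi^s$ and then to $\omega-\omega^s$. Both are $O(1)$. So $u$ is the sum of a primitive of $\omega^s$ and a function bounded in $H^1$. By \eqref{psi}, $|u|\lesssim1+|\log|z-z_c||$. Thus $u$ does not concentrate at $z_*$, and it converges strongly. The last assertion of Proposition \ref{p3} gives (i).

{\it Step 4: a zero at the wall.} Put
\[
\varkappa=|W(0)|+\delta\to0,\qquad l=(h/\varkappa)^{1/2}\le\delta\le\varkappa .
\]
We have $z_c\lesssim\varkappa$, so $|\phi(z_c)|\lesssim\varkappa^{1/2}$. Therefore \eqref{psi} gives
\[
|X^s(0)|\lesssim\varkappa^{-1/2},\qquad|(X^s)'(0)|\lesssim\varkappa^{-3/2},\qquad\Big\|\int_0^z\omega^s\Big\|\lesssim\varkappa^{1/2}|\log\varkappa| .
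\]
The boundary conditions are $\xi(0)=0$ and, by \eqref{e2}, $ih\mu\omega'(0)=-P(0)$. We lift the values $\xi^s(0)$ and $(\omega^s)'(0)$ by bump functions of width $l$. The lifts are $O(1)$. Since $hl^{-2}=\varkappa\lesssim\lW$ on $[0,l]$, they contribute $\lW O(1)$ to \eqref{X}.

To lift $P(0)$, let $\omega^b$ be the multiple of $\sa(\zeta+z/\delta_1)$ with $ih\mu(\omega^b)'(0)=-1$. It satisfies
\[
\rho(0)\big(W(0)+W'(0)z\big)\omega^b+ih\mu(\omega^b)''=0,\qquad\int_0^\infty\omega^b\,dz=K .
\]
By \eqref{a1} and \eqref{a2},
\[
|\omega^b|\lesssim(\varkappa l)^{-1}e^{-c_0z/l},\qquad|K|\sim\varkappa^{-1}.
\]
The error made by freezing the coefficients is at most $Cz(\varkappa+z)|\omega^b|$. Also $(\varkappa+z)/\lW\lesssim1+z/\delta$. So this error, divided by $\lW$, has norm $O(l^{1/2}/\varkappa)=o(|K|)$. Likewise $\|\int_z^\infty\omega^b\|=o(|K|)$.

Now apply \eqref{airy}, with the Dirichlet condition for $\xi$ and then the Neumann condition for $\omega$. We obtain
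\[
\omega=\omega^s+P(0)\omega^b+\omega_1,\qquad\|\omega_1\|\le C+o(|KP(0)|).
\]
Integrating from $u(0)=0$,
\[
\Big\|u-KP(0)-\int_0^z(\omega_1-a^2\phi)\Big\|=o(1+|KP(0)|).
\]
Since $u=O(1)$, the numbers $KP(0)$ are bounded. Then $\omega_1=O(1)$, $u$ converges strongly, and (ii) follows.
\end{pf}

\subsection{Large Wave Numbers}

\begin{lemma}\label{l4}
The case $\alpha\to\infty$ is impossible.
\end{lemma}

\begin{pf}
By \eqref{range}, $c_*\in[0,1]$ is real.

{\it Step 1: the weight.} If $c_*=1$ we take $\varpi=1$, and $\|V\|\le\nu^{-C}$ follows from \eqref{loc}.

If $c_*<1$, then (H3) allows us to fix $y_1<y_2<y_3<y_4$ such that
\[
U(y_1)>c_*,\qquad\rho(U-c_*)^2<\gamma\quad\mbox{on }[0,y_4].
\]
We take $\varpi=e^{-\sqrt\alpha\,(y-y_3)_+}$, and put $M=\max_{[0,y_3]}\cN\le1$. On $[0,y_3]$ we have $\|(\bu,p)\|\lesssim M$ and $\nu\|\xi\|^2\lesssim M^2$. Apply Lemma \ref{l1}(b) with $D_*=D(\infty)$ and with $\chi$ rising from $0$ to $1$ on $[y_1,y_2]$. Together with \eqref{seq} it gives $\|V\|\le\nu^{-C}M$ and
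\begin{equation}\label{out}
\sigma\|\tilde V\|^2_{L^2(y>y_2)}+\nu\|\cE\|^2_{L^2(y>y_2)}\lesssim M^2 .
\end{equation}

{\it Step 2: if $c_*<1$, then $y^*\le y_4$.} Use \eqref{slow} on $[y_2,\infty)$ in the unscaled variables, that is, with $w=\ell=1$, $a=\alpha$ and $ah=\nu$. Put $m_1=\rho(\re W)^2$ and
\[
E=m_1^2|Z_2|^2+(m_1/\gamma-1)|Z_1|^2 .
\]
The mixed terms in $E'$ cancel, and
\[
E'=m_1'\big(2m_1|Z_2|^2+|Z_1|^2/\gamma\big)+O\big(\sigma|Z|^2+\nu\alpha|Z|\cE\big).
\]
Since $\Theta'\le0$, we have $m_1'\gtrsim e^{-y}$. Integrate this identity against a cutoff which rises on $[y_2,y_3]$, and use \eqref{out} and $\nu\le\sigma$. The result is
\begin{equation}\label{rel}
\int_{y_3}^\infty e^{-y}(|v|^2+|p|^2)\,dy\lesssim\alpha M^2 .
\end{equation}

Suppose that $y^*>y_4$. Then $w(y^*)\sim1$ and $h_*=0$. The nonzero limit in Lemma \ref{l3} has constant $W$, and $u=-p/(\rho W)$. So its components $(\phi,p)$ are not both zero on $[0,1]$. By \eqref{rel} and the choice of $y^*$,
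\[
1\lesssim\alpha\int_{y^*}^{y^*+\ell}(|v|^2+|p|^2)\,dy\lesssim\alpha^2e^{y^*}M^2\le\alpha^2e^{y^*-2\sqrt\alpha\,(y^*-y_3)}\to0 .
\]
This is absurd.

{\it Step 3: the limit vanishes.} In the limit $a=1$, $\rho$ is constant and $W$ is affine. The ratios $\varpi(\bar y+\ell z)/\varpi(\bar y)$ tend to $1$. So the $L^2$ norms of $\phi$ and $u$ on unit intervals are bounded, and the other unknowns grow at most polynomially.

Suppose first that $h_*=0$. If $w=0$ in the limit, then \eqref{ray} gives $u=-\phi'$, and $\phi''=\phi$ away from the zero of $W$. Since $(\rho W')'=0$, Lemma \ref{l3} shows that $u$ is continuous there. So $\phi''=\phi$ everywhere. If $w>0$ in the limit, then $W$ is a real constant and
\[
\phi''=(1-k\rho W^2)\phi .
\]
The coefficient is positive, by Step 2 if $c_*<1$ and by (H3) if $c_*=1$. In either case $\phi$ is bounded and vanishes at the wall, if there is one. Hence $\phi=0$, and then $u=p=0$.

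Suppose next that $h_*>0$. Then $w=0$, $u=-\phi'$ and $\omega=\phi-\phi''$, and \eqref{e5} becomes
\begin{equation}\label{cou}
\rho W\omega+ih_*\mu(\omega''-\omega)=0 .
\end{equation}
Multiply by $e^{-|z|}\bar\omega$ and take the imaginary part. If $I=\R$, or if $\omega(0)=0$, this gives
\[
\int e^{-|z|}\big(|\omega'|^2+|\omega|^2-|\omega'||\omega|\big)dz\le0,
\]
so $\omega=0$.

If $I=[0,\infty)$, it follows that $\omega$ is a multiple of the decaying solution of \eqref{cou}. That solution is a decaying exponential if $W'=0$. Otherwise it is $\sa(\zeta'+z/\delta')$, with $\im\zeta'<0$ and $\delta'>0$. The conditions $\phi(0)=\phi'(0)=0$ give $\int_0^\infty e^{-z}\omega\,dz=0$. By \eqref{a3}, again $\omega=0$.

Thus $\phi=u=0$, and $p=P=0$ by \eqref{e2}. Now $\xi$ solves an equation of the form \eqref{cou} and vanishes at the wall, so $\xi=0$. In all cases we contradict Lemma \ref{l3}.
\end{pf}

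\subsection{Bounded Wave Numbers}

Now $\alpha$ converges, $\ell=1$, $a=\alpha$ and $h_*=0$. Also $w(y)\sim|1-c|+e^{-y}$. We take
\[
\varpi=e^{-\Lambda(y-y_e)_+},
\]
where $\Lambda$ is a large constant. Then \eqref{loc} gives $\|V\|\le\nu^{-C}$. Where $W\ne0$, the limit system \eqref{ray} reads
\begin{equation}\label{peta}
p'=a^2m\eta,\qquad\eta'=(m^{-1}-k)p,\qquad u=-W'\eta-p/(\rho W).
\end{equation}
The quantity $\cJ=\re(\bar p\eta)$ satisfies
\begin{equation}\label{J}
\cJ'=\re(m^{-1}-k)\,|p|^2+a^2\re m\,|\eta|^2 .
\end{equation}

\begin{lemma}\label{l5}
The sequence $y^*-y_e$ is bounded. If $I=\R$, then $k=0$ in the limit, $u$ is bounded near $-\infty$, and $\phi,\cJ\to0$ as $z\to-\infty$.
\end{lemma}

\begin{pf}
Suppose that $y^*-y_e\to+\infty$. Then \eqref{peta} has constant coefficients on $\R$, with eigenvalues bounded independently of $\Lambda$. The choice of $y^*$ shows that the limit is $O(e^{\Lambda z})$ as $z\to-\infty$. For $\Lambda$ large, the limit must be zero. So $y^*-y_e$ is bounded above, and $w\sim e^{-\bar y}$.

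Write $W_\infty=W(+\infty)$. By (H1)--(H3), the limiting coefficients satisfy
\begin{equation}\label{lim}
W'\sim e^{-z},\qquad Q:=(\rho W')'<0,\qquad k\rho|W-W_\infty|^2\le1-c_0 .
\end{equation}

Let $I=\R$. Then $w\to0$, so $k=0$. Near $-\infty$ we have $|W|\sim e^{-z}$ and $W/|W|\to-1$. The bound on $\cN$ and the equations show that $\phi$, $u$ and $p/W$ are bounded there. So $\cJ$ is bounded, while $\cJ'\gtrsim|p/W|^2$. Hence $p/W$ is square integrable near $-\infty$. Since $\eta(-\infty)=0$, we have $\phi=W\int_{-\infty}^zp/m\to0$. Thus $\cJ\to0$ as well.

Finally, suppose that $y^*-y_e\to-\infty$. Then $W_\infty=0$, $W\sim-e^{-z}$ is real, and $\phi$ and $p/W$ are bounded on $I$. By \eqref{lim}, $\cJ'\gtrsim|p/W|^2$. Also $|\cJ|\lesssim|p/W|$. Therefore $p/W\in L^2$, and $\cJ$ tends to $0$ at both ends of $I$. So $p=0$ and $\eta$ is constant. Since $\phi$ vanishes at the left end, the limit is zero. This contradicts Lemma \ref{l3}.
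\end{pf}

It follows that $W_\infty\neq0$ in the limit. We next determine the behavior at $+\infty$. Put
\[
m_\infty=m(+\infty),\qquad\beta=(1-km_\infty)^{1/2}=\Big(1-\frac{(1-c)^2}{\gamma\Theta_\infty}\Big)^{1/2},\qquad\re\beta>0 .
\]
Let $\beta_*=\lim\beta$.

\begin{lemma}\label{l6}
{\rm(i)} If the limit $W$ is real, then $W_\infty\im(\bar\eta p)\ge0$ for large $z$.

{\rm(ii)} If $\beta_*\ne0$ and $\lim a>0$, then the limit $(p,\eta)$ is bounded near $+\infty$, and $\beta_*p+am_\infty\eta=O(e^{-z})$.

{\rm(iii)} If $\beta_*\neq0$ and $a\to0$, then the limit has $p=0$. Near $+\infty$ it has $\eta=\eta_*$, a constant. Along the sequence,
\begin{equation}\label{ack}
P(0)=-am_\infty\eta_*/\beta+o(a+h).
\end{equation}
\end{lemma}

\begin{pf}
Use \eqref{action} with $\chi$ rising on $[y_e+L,y_e+L+1]$. By Lemma \ref{l3}, $\tilde V$ and $U'\eta$ are bounded in $L^2$ on that interval. Dividing by $aw$, we get in the rescaled variables
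\begin{equation}\label{flux}
c_0h\|\chi\cE\|^2\le\int(\chi^2)'\im\big(\overline{W_\infty\eta}\,p\big)\,dz+Ch .
\end{equation}
If the limit $W$ is real, then \eqref{peta} shows that $\im(\bar\eta p)$ is constant on every interval where $W\neq0$. So \eqref{flux} gives (i).

Put $\Pi=|P(0)|+a+h$, which is bounded. By \eqref{e3}, $P=P(0)+O(a^2)$ on bounded intervals. Hence \eqref{flux} gives $h\|\chi\cE\|^2\lesssim\Pi$. In particular $h\chi\cE\to0$ in $L^2$. By \eqref{slow}, $\tilde\eta$ converges locally uniformly to the limit $\eta$ on $\{\chi=1\}$.

Let $c_i=-\im W$ in the rescaled variables, so that still $h/c_i\to0$. We have $\re\beta\gtrsim c_i$. Indeed, if $k\to0$ then $\beta\to1$. Otherwise we use the inequality $\re\sqrt{1-\tau^2}\ge|\im\tau|$. Therefore, on $\{\chi=1\}$,
\begin{equation}\label{err}
(a\re\beta)^{-1/2}\|\mathsf e\|\lesssim(h/c_i)^{1/2}(a\Pi)^{1/2}=o(\Pi).
\end{equation}

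The functions $R_\pm=\beta Z_1\pm m_\infty Z_2$ satisfy $|R_+|+|R_-|\sim|Z|$ and
\[
R_\pm'=\pm a\beta R_\pm+O(ae^{-z}|Z|)+O(|\mathsf e|).
\]
For each $n$, $Z$ belongs to $H^1$ near infinity. Integrate the equation for $R_+$ from $+\infty$, and the equation for $R_-$ from a large fixed point $z_1$. The term $O(ae^{-z}|Z|)$ can be absorbed, and $|Z(z_1)|\lesssim\Pi$. With \eqref{err} we obtain
\[
\sup_{z\ge z_1}|Z|\lesssim\Pi,\qquad|R_+(z)|\le Cae^{-z}\Pi+o(\Pi)\quad(z\ge z_1).
\]
This gives (ii). If $a\to0$, it gives
\[
\beta P(0)+am_\infty\tilde\eta(z_1)=o(|P(0)|+a+h),
\]
which implies (iii).
\end{pf}

\begin{lemma}\label{l7}
The case of bounded $\alpha$ is impossible.
\end{lemma}

\begin{pf}
We show that the limit in Lemma \ref{l3} is zero. There are three cases.

{\it Case 1: $W$ has no zero in $I$.} Either $c_i=-\im W>0$, or $W$ is real. In the second situation $I=\R$, because $0\le\re c_*\le1$ and $W_\infty\ne0$. Then $k=0$. In both situations $\re\beta_*>0$.

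If $a=0$, Lemma \ref{l6}(iii) shows that $p=0$ and $\eta$ is constant. The limit is zero because $\phi$ vanishes at the left end.

If $a>0$, the limit is bounded near $+\infty$ by Lemma \ref{l6}(ii). It then tends to zero there, because $\re\beta_*>0$. For real $W$, $\cJ$ vanishes at both ends, and \eqref{J} shows that the limit is zero.

For $c_i>0$, differentiating the first equation of \eqref{ray} gives
\[
(\rho u)'=-Q\phi/W+k\rho W'p-a^2\rho\phi .
\]
From this and \eqref{ray},
\begin{align*}
\im(\bar\phi p)'&=-c_i\big(\rho|u|^2+k|p|^2+a^2\rho|\phi|^2\big)-W'\im(\bar\phi\rho u),\\
\im(\bar\phi\rho u)'&=-c_i\big(2k\rho\re(\bar pu)+Q|\eta|^2\big).
\end{align*}
Let $\tilde W=W-W_\infty$, which is real and negative. Put
\[
\mathcal F=\im(\bar\phi p)+\tilde W\im(\bar\phi\rho u)=-\im(W_\infty\rho u\bar\phi).
\]
Then
\[
\mathcal F'=-c_i\Big(\rho|u|^2+2k\rho\tilde W\re(\bar pu)+k|p|^2+a^2\rho|\phi|^2+\tilde WQ|\eta|^2\Big).
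\]
By \eqref{lim}, the sum of the first three terms in the bracket is nonnegative, and $\tilde WQ>0$. Since $\mathcal F$ vanishes at both ends, $\eta=0$. So the limit is zero.

{\it Case 2: $W$ has an interior zero $z_*$.} Then $W$ is real and $W_\infty>0$. The quantity
\[
\im(\bar\eta p)=-\im(\bar\phi\rho u)
\]
is constant on each side of $z_*$. It is zero on the left, by the condition at the left end. We have $\log(z-i0)=\log|z|-i\pi\mathbf 1_{z<0}$. So Lemma \ref{l3}(i) shows that on the right it equals
\[
\pi\,Q(z_*)\,|\phi(z_*)|^2/W'(z_*).
\]
Since $Q<0$, Lemma \ref{l6}(i) forces $\phi(z_*)=0$. Then $u$ is continuous at $z_*$, $\phi\in C^1$, $\eta$ is continuous, and $p(z_*)=0$.

Thus $\cJ$ vanishes at $z_*$ and at the left end. Between them $|W|\le|W-W_\infty|$, so $m^{-1}>k$ by \eqref{lim}. By \eqref{J}, $p=0$ there, and hence $\eta=0$ there. In particular $p(z_*)=\eta(z_*)=0$. To the right of $z_*$, \eqref{peta} now gives
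\[
|p(z)|\lesssim(z-z_*)^3\max_{[z_*,z]}|\eta|,\qquad|\eta(z)|\lesssim(z-z_*)^2\max_{[z_*,z]}|\eta| .
\]
So the limit vanishes near $z_*$, and hence everywhere.

{\it Case 3: $I=[0,\infty)$ and $W(0)=0$.} This means that $c_*=0$. The free stream is supersonic, so $\beta_*^2<0$. Along the sequence $\im\beta^2>0$ and $\re\beta>0$. Hence
\begin{equation}\label{beta}
\beta_*=i|\beta_*|\ne0 .
\end{equation}

Suppose that $a>0$. The constant $\im(\bar\eta p)=-\im(\bar\phi\rho u)$ is zero, because $\phi(0)=0$ and $u$ is bounded near $0$. On the other hand, Lemma \ref{l6}(ii) and \eqref{beta} give
\[
\im(\bar\eta p)=am_\infty|\eta|^2/|\beta_*|+O(e^{-z}).
\]
So $(p,\eta)\to0$ at $+\infty$. There \eqref{peta} is an integrable perturbation of a constant system with distinct imaginary eigenvalues. Its only solution which tends to zero is zero.

It remains to treat $a\to0$, which contains the Tollmien-Schlichting range. Here $p=0$, $\eta=\eta_*$ and $u=-W'\eta_*$. Suppose that $\eta_*\neq0$. By Lemma \ref{l3}(ii),
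\[
KP(0)\to-W'(0)\eta_* .
\]
Insert \eqref{ack} and \eqref{beta}, and note that $|K|h\lesssim h^{2/3}\to0$. We get
\[
iKa\,\frac{m_\infty}{|\beta_*|}\,(1+o(1))\to-W'(0)<0 .
\]
Here $m_\infty$ has a positive limit. By \eqref{K}, $iK$ is a positive multiple of $G(\zeta)$. So $|\arg G(\zeta)|\to\pi$, which contradicts \eqref{a2}. Thus $\eta_*=0$, and the limit is zero.

In all three cases we contradict Lemma \ref{l3}.
\end{pf}

\subsection{Proof of Theorem \ref{thm3}}

A sequence satisfying \eqref{seq} has a subsequence as in Lemma \ref{l2}, along which $\alpha$ either tends to infinity or converges. Lemmas \ref{l4} and \ref{l7} exclude both possibilities. \hfill$\Box$

\section{Proof of Theorem \ref{thm1}}

In this section we use $\ve^{-1}(t,x,y)$ as independent variables. The viscosities and the conductivity are then $\mu,\lambda,\kappa$. The profiles are functions of $\nu y$, so their derivatives are $O(\nu)$. Define $V$ by \eqref{pert}, and divide the momentum and temperature equations by $1+r$. As long as $\|V\|_{H^2}$ is small, \eqref{NS} becomes
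\begin{equation}\label{nl}
V_t=\mathcal LV+\mathcal Q(V),\qquad\|\mathcal Q(V)\|\lesssim\|V\|_{H^2}^2 ,
\end{equation}
where $\mathcal L$ is the linearized operator.

For fixed $\ve$ we use the classical local theory; see \cite{MN,VZ}. For $H^2$ data satisfying \eqref{BC}, there is a unique solution with
\[
V\in C_tH^2,\qquad(\bu,\vt)\in L^2_tH^3,\qquad(\bu,\vt)_t\in L^2_tH^1 .
\]
It continues as long as $\|V\|_{H^2}$ stays small. So we only need a priori estimates. Put $\sigma=\Gamma\ve$, with $\Gamma$ from Theorem \ref{thm3}.

\begin{lemma}\label{l8}
There is $N_1$ such that, for $\ve$ small, a solution of $V_t=\mathcal LV+f$ on $[0,t_1]$ satisfies
\[
\|e^{-\sigma t}V\|_{L^2(0,t_1;L^2)}\le\ve^{-N_1}\big(\|V(0)\|+\|e^{-\sigma t}f\|_{L^2(0,t_1;L^2)}\big).
\]
\end{lemma}

\begin{pf}
Consider one Fourier mode in $x$. For large $\re s$, the Lax-Milgram theorem on $L^2\times(H_0^1)^3$ solves \eqref{res}. With the basic energy inequality, this shows that $\mathcal L$ generates a semigroup on that mode. By Theorem \ref{thm3} and a Neumann series, the resolvent extends to the whole half plane $\re s\ge\sigma$ in the present variables. Its norm there is at most $\ve^{-C}$, uniformly in the mode.

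If $V(0)=0$, the estimate follows from Plancherel's theorem in $t$ and $x$. In general we subtract $e^{-Ct}e^{t\mathcal L}V(0)$. For $C$ large, its norm in $L^2_tL^2$ is $O(\|V(0)\|)$ by the energy inequality.
\end{pf}

The next lemma recovers the derivatives. Its proof follows the method of Matsumura-Nishida \cite{MN}.

\begin{lemma}\label{l9}
If $\delta_0=\nu+\sup_t\|V\|_{H^2}$ is small, there is a functional $\mathcal H\sim\|V\|_{H^2}^2$ such that
\begin{equation}\label{damp}
\frac d{dt}\mathcal H+c_0\|V\|_{H^2}^2\le C\|V\|^2 .
\end{equation}
\end{lemma}

\begin{pf}
Let $\dot r=r_t+\bu^\ve\cdot\nabla r$, $d=\dv\bu$ and $\omega=u_y-v_x$. Write the system as
\begin{equation}\label{sys}
\begin{gathered}
\dot r+d=g_0,\qquad\rho\bu_t-\mu_0\nabla d-\mu(\omega_y,-\omega_x)+\nabla r=(g_1,g_2),\\
c_v\vt_t-\kappa\Theta\Delta\vt=g_3 .
\end{gathered}
\end{equation}
Here $g_0=-rd+(1+r)v\,\Theta_y/\Theta$. The linear parts of $g_1,g_2,g_3$ involve only $(\bu,\vt)$ and its first space derivatives. Their other terms have the forms $V\nabla^2(\bu,\vt)$, $V\nabla V$, $|\nabla\bu|^2$ and $V^2$, with coefficients smooth in $V$. Put
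\begin{align*}
\cD&=\|r\|_{H^2}^2+\|(\bu,\vt)\|_{H^3}^2+\|(\bu,\vt)_t\|_{H^1}^2,\\
\cG&=\delta_0\cD^{1/2}+\|r\|_{H^1}+\|(\bu,\vt)\|_{H^2}.
\end{align*}
The embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$ give
\[
\|g_0\|_{H^2}+\|\partial_tg_0\|+\sum_{j=1}^3\big(\|g_j\|_{H^1}+\|\partial_tg_j\|_{H^{-1}}\big)\lesssim\cG .
\]
The commutators of $\bu^\ve\cdot\nabla$ with $\partial_t$, or with two space derivatives, applied to $r$, are $O(\delta_0\cD^{1/2})$ in $L^2$. The computations below are justified by the usual regularization.

For $\partial\in\{1,\partial_t,\partial_x^2\}$, apply $\partial$ to \eqref{sys} and test with $\partial V$. The boundary conditions are preserved, and we get
\begin{equation}\label{n1}
\frac d{dt}\int\big(|\partial r|^2+\rho|\partial\bu|^2+c_v|\partial\vt|^2\big)+c_0\|\nabla\partial(\bu,\vt)\|^2\lesssim\cG\cD^{1/2}.
\end{equation}
The mass equation and the normal momentum equation give
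\[
\mu_0\partial_y\dot r+r_y=g_2+\mu_0\partial_yg_0-\rho v_t-\mu\omega_x .
\]
Apply $\partial\in\{\partial_x,\partial_y\}$ and take the square of the $L^2$ norm. This yields
\begin{equation}\label{n2}
\mu_0\frac d{dt}\|\partial r_y\|^2+c_0\|\partial(r_y,d_y)\|^2\lesssim\|\nabla v_t\|^2+\|\partial\omega_x\|^2+\cG\cD^{1/2}.
\end{equation}
For $\partial=\partial_x$, the first two terms on the right are controlled by the dissipation in \eqref{n1}.

Next apply $\partial_x^2$ to the momentum equation. Test it, mode by mode, with the field \eqref{bog} built from $r_{xx}$. This bounds $r_{xx}$. The tangential momentum equation then bounds $\omega_{xy}$, and we obtain
\[
\|r_{xx}\|+\|\omega_{xy}\|\lesssim\|\nabla\bu_{xx}\|+\|\nabla\bu_t\|+\cG .
\]
So the right side of \eqref{n2} is controlled for $\partial=\partial_y$ as well. The tangential momentum equation also gives
\[
\|\omega_{yy}\|\lesssim\|\nabla u_t\|+\|(r_{xy},d_{xy})\|+\cG .
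\]
All third derivatives of $\bu$ are combinations of $\nabla\bu_{xx}$, $\nabla d_y$ and $\nabla\omega_y$. The last equation of \eqref{sys} bounds $\nabla^3\vt$ by $\nabla\vt_t$, $\nabla\vt_{xx}$ and $\cG$.

Now add a large multiple of the three inequalities \eqref{n1} to the two inequalities \eqref{n2}. We obtain a functional $\mathcal H$ with
\[
\frac d{dt}\mathcal H+c_0\cD\lesssim\cG\cD^{1/2},\qquad\mathcal H\sim\|V\|^2+\|V_t\|^2+\|V_{xx}\|^2+\|\nabla r_y\|^2 .
\]
Elliptic regularity in \eqref{sys} shows that $\mathcal H\sim\|V\|_{H^2}^2$. By interpolation, $\cG\le2\delta_0\cD^{1/2}+C_{\delta_0}\|V\|$. Fixing a sufficiently small upper bound for $\delta_0$, we get \eqref{damp}.
\end{pf}

\noindent\textbf{Proof of Theorem \ref{thm1}.} Define
\[
\mathcal X(t_1)^2=\sup_{t\le t_1}e^{-2\sigma t}\|V\|_{H^2}^2+\int_0^{t_1}e^{-2\sigma t}\|V\|_{H^2}^2\,dt .
\]
Multiply \eqref{damp} by $e^{-2\sigma t}$ and integrate. Then use Lemma \ref{l8} and \eqref{nl}. For some $N_2$ we find
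\[
\mathcal X(t_1)\le\ve^{-N_2}\Big(\|V(0)\|_{H^2}+\mathcal X(t_1)\sup_{t\le t_1}\|V\|_{H^2}\Big).
\]
Therefore, as long as $\|V\|_{H^2}\le\frac12\ve^{N_2}$,
\begin{equation}\label{fin}
\|V(t)\|_{H^2}\le2\ve^{-N_2}e^{\sigma t}\|V(0)\|_{H^2}.
\end{equation}

The $H^2$ norm of $V$ in the present variables, and that of $\cU^\ve-\cU^\ve_s$ in the original ones, differ by a factor at most $C\ve^{-2}$. Take $N=N_2+5$. Under \eqref{data}, the right side of \eqref{fin} is at most $C\ve^{N_2+8}$ for $t\le T/\ve$. By continuity, \eqref{fin} holds on this whole interval. Returning to the original variables gives \eqref{main}. \hfill$\Box$

\section{Proof of Theorem \ref{thm2}: Vanishing Dissipation Limit}

Apply Theorem \ref{thm1} with $T=\Gamma^{-1}|\log\ve|$, so that $e^{-\Gamma T}=\ve$. It gives
\[
\|\cU^\ve(t)-\cU^\ve_s\|_{H^2}\le\ve^N,\qquad0\le t\le T .
\]
By Sobolev embedding, the same bound holds, up to a constant, in $L^q$ for $2\le q\le\infty$. By \eqref{layer} and (H1), $\|\cU_s^\ve-\cU^E\|_{L^q}$ is a positive constant times $\ve^{1/(2q)}$. Since $N\ge1$, the triangle inequality completes the proof. \hfill$\Box$

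\end{document}
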